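\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Ang}{\mathcal N}
\newcommand{\ea}{\mathsf a}
\newcommand{\eb}{\mathsf b}
\newcommand{\Leg}{\mathsf P}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Doubly exponential stability of the semi-major axes in the planar three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Abstract}
We prove that, in the planar planetary three-body problem with small eccentricities, the semi-major axes are stable for a doubly exponential time. The initial conditions may be resonant or not. If $\eps$ is the size of the planetary masses, the axes vary by $O(\eps^{1/2})$ up to time $\exp\exp(c\eps^{-2/5})$, and by $O(\eps^{3/8})$ up to time $\exp\exp(c\eps^{-1/2})$. Around a periodic torus they vary by $O(\eps^{1/2})$ up to time $\exp\exp(c\eps^{-1/2})$. When the ratio of the axes is bounded away from $1$, at most finitely many ratios of the two planetary masses are excluded. With a single exponential, the same estimates hold for all mass ratios, for larger eccentricities, and in space.

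\section{Introduction}
The question whether the semi-major axes of a planetary system can drift goes back to Laplace and Lagrange. KAM theory excludes such a drift on a Cantor set of initial conditions of positive measure; for the planar three-body problem this is due to Arnold \cite{Arn}. On open sets, the available results have the form
\begin{equation}\label{nek}
|a_j(t)-a_j(0)|\le C\eps^{\eb}\qquad\text{for }|t|\le\exp(c\eps^{-\ea}),
\end{equation}
where $\eps$ is the size of the planetary masses. The first one is due to Nekhoroshev \cite{Nek}. Using Lochak's periodic averaging \cite{Loc}, Niederman \cite{Nie} obtained $\ea=\eb=1/4$ for two planets, and better estimates around resonances. Barbieri and Niederman \cite{BN} treated the neighbourhood of a periodic torus of the planar problem with explicit constants. As $\eps\to0$, their theorem gives \eqref{nek} with $\ea=\eb=1/2$. Pinzari \cite{Pin} verified a steepness condition for the planar problem with well separated orbits, and deduced exponential stability of the eccentricities as well, away from mean-motion resonances. For three planets, in a regime not covered by these results, the axes can drift in polynomial time \cite{CFG}.

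For general quasi-convex systems with $n$ degrees of freedom, Bounemoura and Marco \cite{BM} brought $\ea$ close to $1/(2(n-1))$, at the cost of a small $\eb$. Zhang and Zhang \cite{ZZ} brought it close to $1/(2(n-2))$, which is optimal. In general, therefore, an estimate valid for all initial conditions cannot go beyond a single exponential. Doubly exponential times are known near Diophantine invariant tori, by the work of Morbidelli and Giorgilli \cite{MG} and of Bounemoura, Fayad and Niederman \cite{BFN}. To our knowledge, no such time has been obtained in the planetary problem on a set of initial conditions that is independent of $\eps$ and includes the resonances.

The present work has three aims.
\begin{enumerate}
\item To replace the time $\exp(c\eps^{-1/2})$ of \cite{BN} by $\exp\exp(c\eps^{-1/2})$, for small eccentricities and with the same order $\sqrt\eps$ of confinement.
\item To drop the assumption that the motion starts near a periodic torus. For all initial values of the axes we obtain doubly exponential times with $(\ea,\eb)=(2/5,1/2)$ and $(\ea,\eb)=(1/2,3/8)$.
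\item To prove \eqref{nek} with these two pairs of exponents, in place of $(1/4,1/4)$, in the spatial problem and without small eccentricities.
\end{enumerate}
Our results are asymptotic. Unlike \cite{BN}, we do not compute the constants.

The gain comes from the degeneracy of the Kepler problem. Since the perihelia turn with speed $O(\eps)$, each resonance of moderate order stays close to one value of the ratio $\nu$ of the mean motions. The conservation of energy forces a drifting orbit to change $\nu$, and so to cross the gaps between these resonances. In a suitable gap, both mean longitudes can be averaged up to an exponentially small remainder, and in the plane the averaged system is integrable. A second averaging, with this remainder as small parameter, shows that the crossing takes a doubly exponential time.

Several ingredients are borrowed. Applying Nekhoroshev's argument to the remainder of a normal form is the idea of \cite{MG}, also used in \cite{ZZ}. That a drifting orbit must meet prescribed frequency ratios is exploited in \cite{BM}. The averaging schemes are variants of those of Neishtadt \cite{Nei} and P\"oschel \cite{Pos}. The integrability of the planar secular system is used in \cite{Arn,Pin}.

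Section \ref{s:not} fixes the notations. Section \ref{s:plane} states and proves the main theorem. Section \ref{s:space} deals with the spatial problem, and section \ref{s:ex} with the $5:2$ resonance and the limits of the result. Two lemmas on the secular system are proved in the appendices.

\section{Notations}\label{s:not}
Vectors carry the hermitian norm, with two exceptions: $|k|=\sum|k_i|$ for integer vectors, and imaginary parts of angles carry the maximum norm. We write $S_r$ for the open complex $r$-neighbourhood of a set $S$, and $B(\xi)$ for the closed real ball of radius $\xi$ centred at $0$. The flow of a hamiltonian $\chi$ is $\Phi^t_\chi$, and $\frac{d}{dt}F\circ\Phi^t_\chi=\{F,\chi\}\circ\Phi_\chi^t$.

The coordinates are $(\Lambda,\lambda,z)\in\R^2\times\T^2\times\R^4$, with $z=(x_1,x_2,y_1,y_2)$. The average over $\lambda$ is $\langle\cdot\rangle$. We put
\[
\zeta_j^\pm=\frac{x_j\pm iy_j}{\sqrt2},\qquad \Gamma_j=\zeta_j^+\zeta_j^-,\qquad J=(\Lambda_1,\Lambda_2,\Gamma_1,\Gamma_2),\qquad \Delta_R=\{|\zeta_j^\pm|<R\}.
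\]

\begin{definition}
Given a compact set $S\subset\R^2$ and $\xi>0$, let
\[
\D_{r,\sigma}=S_r\times\{|\im\lambda|<\sigma\}\times B(\xi)_\sigma .
\]
For $F=\sum_kF_k(\Lambda,z)e^{ik\cdot\lambda}$, let $\|F\|_{r,\sigma}=\sum_k\sup|F_k|\,e^{|k|\sigma}$, the supremum being taken over $S_r\times B(\xi)_\sigma$.
\end{definition}

We recall the usual estimate for Lie series (compare \cite{Pos}). Let $r'\le\sigma'$ and $\theta=C\|\chi\|_{r,\sigma}/(r'\sigma')$, where $C$ is a suitable constant depending only on the dimension. If $\theta\le1/2$ and $|t|\le1$, then $\Phi^t_\chi$ maps $\D_{r-2r',\sigma-2\sigma'}$ into a compact subset of $\D_{r-r',\sigma-\sigma'}$, and
\begin{equation}\label{lie}
\begin{split}
\|\{F,\chi\}\|_{r-r',\sigma-\sigma'}&\le\theta\|F\|_{r,\sigma},\\
\|F\circ\Phi^t_\chi-F\|_{r-2r',\sigma-2\sigma'}&\le2\theta\|F\|_{r-r',\sigma-\sigma'}.
\end{split}
\end{equation}
The first line is Cauchy's inequality. For the second, split the loss of domain into $j$ equal parts: this bounds the $j$-fold bracket with $\chi$ by $(j\theta/e)^j\|F\|\le j!\,\theta^j\|F\|$.

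The letters $c,C$ denote positive constants that may change from line to line. They never depend on $\eps$, on the solution, or on the index of an iteration.

\section{The plane, planetary three-body problem}\label{s:plane}
\subsection{Hamiltonian framework}
The gravitational constant and the mass of the Sun are set equal to $1$. The planets have masses $\eps m_j$, heliocentric positions $\mathbf r_j$ and barycentric momenta $\eps\mathbf p_j$, with $m_1,m_2>0$ fixed. The motion is governed by
\[
H=\sum_{j=1}^2\Big(\frac{|\mathbf p_j|^2}{2m_j}-\frac{m_j}{|\mathbf r_j|}\Big)+\eps\Big(\frac{|\mathbf p_1+\mathbf p_2|^2}{2}-\frac{m_1m_2}{|\mathbf r_1-\mathbf r_2|}\Big).
\]
Let $a_j,e_j,\varpi_j,\lambda_j$ be the semi-major axes, eccentricities, longitudes of perihelia and mean longitudes of the two Kepler problems in the first sum. Both planets revolve in the same direction. Poincar\'e's variables are defined by
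\[
\Lambda_j=m_j\sqrt{a_j},\qquad \Gamma_j=\Lambda_j\Big(1-\sqrt{1-e_j^2}\Big),\qquad \zeta_j^\pm=\sqrt{\Gamma_j}\,e^{\mp i\varpi_j}.
\]
They differ by $O(\eps)$ from those built on the Jacobi coordinates used in \cite{BN}, which does not affect our statements. In these variables
\[
H=H_K(\Lambda)+\eps P(\Lambda,\lambda,z),\qquad H_K=-\sum_{j=1}^2\frac{m_j^3}{2\Lambda_j^2}.
\]
The angular momentum $\Ang=\Lambda_1+\Lambda_2-\Gamma_1-\Gamma_2$ commutes with $H_K$ and $P$. We write
\[
\omega=\nabla H_K,\qquad\alpha=\frac{a_1}{a_2},\qquad\kappa=\frac{\Lambda_1}{\Lambda_2}=\frac{m_1}{m_2}\sqrt\alpha,\qquad\nu=\frac{\omega_2}{\omega_1}=\alpha^{3/2},
\]
and we work in the region $\alpha<1$. The functions $(H_K,\nu)$ are global coordinates on the space of the $\Lambda$'s.

The secular hamiltonian $g_0=\langle P\rangle$ equals $-m_1m_2\langle|\mathbf r_1-\mathbf r_2|^{-1}\rangle$ plus a function of $\Lambda$. With $\psi=\varpi_1-\varpi_2$, one has \cite[ch.~7]{MD}
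\begin{equation}\label{LL}
\Big\langle\frac{a_2}{|\mathbf r_1-\mathbf r_2|}\Big\rangle=\frac12b_{1/2}^{(0)}+\frac\alpha8b^{(1)}_{3/2}(e_1^2+e_2^2)-\frac\alpha4b^{(2)}_{3/2}e_1e_2\cos\psi+O(|e|^4).
\end{equation}
The Laplace coefficients $b^{(j)}_s(\alpha)$ are positive. Hence the quadratic part of $g_0$ is $\frac12(x\cdot\mathsf Mx+y\cdot\mathsf My)$, where $\mathsf M(\Lambda)$ is symmetric and not diagonal. Its eigenvalues $\Omega_1,\Omega_2$ are therefore distinct, and it is diagonalized by a rotation of analytic angle $\vartheta(\Lambda)$. The time-one flow of $\vartheta(\Lambda)(x_1y_2-x_2y_1)$ performs this rotation and preserves $\Lambda$ and $|z|$. We apply it once and for all, keeping the same notations, so that
\[
g_0=\Omega_0(\Lambda)+\Omega_1(\Lambda)\Gamma_1+\Omega_2(\Lambda)\Gamma_2+O(|z|^4),\qquad\Omega_1\ne\Omega_2 .
\]

\subsection{Analyticity widths, convexity and non-degeneracy}\label{s:widths}
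We need a uniform version of the convergence of the Birkhoff normal form for integrable systems with two degrees of freedom \cite{Rus}. It is proved in appendix \ref{a:sec}.

\begin{lemma}[Secular normal form]\label{l:sec}
There is an absolute constant $\eta>0$ with the following property. Let $g=\Omega_0+\Omega_1\Gamma_1+\Omega_2\Gamma_2+f$ be holomorphic on $\Delta_{4R}$ and commute with $\Gamma_1+\Gamma_2$. Assume that $\Omega_1\neq\Omega_2$ and $|f|\le\eta|\Omega_1-\Omega_2|R^2$. Then there is a holomorphic symplectic map $\varphi:\Delta_{2R}\to\Delta_{3R}$, preserving $\Gamma_1+\Gamma_2$ and the origin, such that
\[
g\circ\varphi=\bar g(\Gamma_1,\Gamma_2).
\]
It is a limit of compositions of time-one flows of functions $\chi_j$ with $\sum\sup|\chi_j|\le R^2$. The construction does not depend on $R$ and is holomorphic in any parameters. For real data, $\varphi$ is a diffeomorphism of each ball $B(R')$ with $R'\le R$.
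\end{lemma}

This defines the germ $\bar g_0(\Lambda,\Gamma)$ at $\Gamma=0$. Put $\partial=\partial_{\Gamma_1}-\partial_{\Gamma_2}$. The next lemma is proved in appendix \ref{a:nd}.

\begin{lemma}[Non-degeneracy]\label{l:nd}
There is a set $\mathcal E\subset\,]0,1[\,\times\,]0,\infty[$, with only finitely many points in $\{\alpha\le\alpha_+\}$ for each $\alpha_+<1$, such that
\[
|\partial^3\bar g_0(\Lambda,0)|+|\partial^4\bar g_0(\Lambda,0)|>0\qquad\text{whenever }(\alpha,\kappa)\notin\mathcal E.
\]
\end{lemma}

Let $\K_0\subset\{\alpha<1\}$ be a compact set of values of $\Lambda$ on which $(\alpha,\kappa)\notin\mathcal E$. Let $\K$ be a compact neighbourhood of $\K_0$ with the same properties. We make the following choices, in this order.
\begin{itemize}
\item We take $\xi>0$ and $0<\sigma_0\le1$ so small that $P$ is holomorphic and bounded on $\K_{3\sigma_0}\times\{|\im\lambda|<3\sigma_0\}\times B(\xi)_{3\sigma_0}$, and that $|\Omega_1-\Omega_2|\ge c$ on $\K_{\sigma_0}$. Then $\|P\|_{2\sigma_0,2\sigma_0}\le M$ for some $M$ and all $S\subset\K$.
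\item We take $R$ so small that $\Delta_{4R}\subset B(\xi)_{\sigma_0/2}$, and that $g_0$ satisfies the hypothesis of lemma \ref{l:sec}, with $\eta/3$ in place of $\eta$, for all $\Lambda\in\K_{\sigma_0}$.
\item We take $0<\xi_0\le\min(R,\xi)/4$ so small that
\begin{equation}\label{nd}
|\partial^3\bar g_0|+|\partial^4\bar g_0|\ge c\qquad\text{for }\Lambda\in\K,\ |z|\le4\xi_0.
\end{equation}
\end{itemize}
Finally, $H_K$ is uniformly concave on $\K$.

\subsection{Stability over doubly exponential times}
\begin{theorem}[Stability for the whole system]\label{main}
Let $m_1,m_2,\K_0$ and $\xi_0$ be as above. There exist $\eps_0,c,C>0$ such that, for $0<\eps<\eps_0$, every solution with $\Lambda(0)\in\K_0$ and $|z(0)|\le\xi_0$ satisfies
\begin{equation}\label{conf}
|\Lambda(t)-\Lambda(0)|+\big||z(t)|^2-|z(0)|^2\big|\le C\eps^{\eb}
\end{equation}
for all
\[
|t|\le\exp\big(\exp(c\,\eps^{-\ea})\big),
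\]
with each of the following pairs of exponents:
\begin{enumerate}
\item[(i)] $(\ea,\eb)=(2/5,1/2)$, with no further condition;
\item[(ii)] $(\ea,\eb)=(1/2,3/8)$, with no further condition;
\item[(iii)] $(\ea,\eb)=(1/2,1/2)$, if $\nu(0)$ lies outside a set of measure at most $C\eps^{1/4}$;
\item[(iv)] $(\ea,\eb)=(1/2,1/2)$, if $|\nu(0)-p/q|\le R_0\sqrt\eps$. Here the rational $p/q$ and the number $R_0$ are arbitrary but fixed, and $\eps_0,c,C$ may depend on them.
\end{enumerate}
Given $\alpha_+<1$, for all but finitely many values of $m_1/m_2$ every compact set $\K_0\subset\{\alpha\le\alpha_+\}$ is allowed.
\end{theorem}

Note that the bound $\xi_0$ on the eccentricities is independent of $\eps$. The proof has two parts. We show that certain values of $\nu$ are very hard to cross, and then that such values occur close to any initial condition.

\subsubsection{Barriers for the actions}
\begin{definition}
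Let $D\ge1$ and $Q\ge\eps^{-1/4}$. A number $\nu_*\in\,]0,1[$ is \emph{$Q$-admissible} if there is an irreducible fraction $p/q$ such that $u=|\nu_*-p/q|$ satisfies
\begin{equation}\label{adm}
1\le q\le Q,\qquad D\sqrt\eps\le qu\le 2/Q,\qquad u\ge D\eps^2q^3 .
\end{equation}
\end{definition}

\begin{theorem}[Barrier]\label{barrier}
If $D$ is large enough, there exist $C_0,c,\eps_0>0$ with the following property. Let $\eps<\eps_0$ and let $\nu_*$ be $Q$-admissible. Suppose that, on some time interval, a solution satisfies $\dist(\Lambda,\K_0)\le\eps^{1/4}$ and $|z|\le2\xi_0$, and that $\nu$ takes both values $\nu_*\pm C_0\sqrt\eps$. Then this interval is longer than $\exp\exp(cQ)$.
\end{theorem}

In the proof, constants do not depend on $\nu_*,p,q,Q$ or $D$. We take $D$ large and then $\eps$ small. Put
\[
S=\{\Lambda\in\K:\nu(\Lambda)=\nu_*\},\qquad\rho=\min(1/q,\,q^2u).
\]
Conditions \eqref{adm} give $1/q\ge1/Q\ge qu/2\ge D\sqrt\eps/2$, and hence
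\begin{equation}\label{small}
\rho\ge\frac{qu}2\ge\frac{D\sqrt\eps}2,\qquad u\ge\frac{D^2\eps}2,\qquad\frac{\eps^2}{\rho^3}\le\frac uD,\qquad\frac{\eps Q}{qu}\le\frac2{D^2}.
\end{equation}
For the third inequality, use the last condition of \eqref{adm} if $\rho=1/q$, and $(qu)^4\ge D^4\eps^2$ if $\rho=q^2u$.

Let $L=16/\sigma_0$ and $m=\lfloor Q/(4L)\rfloor$. With a small constant $c_0$ to be chosen, define
\[
K_n=L\min\big((n+1)^2,m\big),\qquad r_n=c_0\Big(u+\frac\rho{(n+1)^4}\Big),
\]
\[
\sigma_{n+1}=\sigma_n-\frac{\sigma_0}8\Big(\frac1{(n+1)^2}+\frac1m\Big).
\]
Then $\sigma_n\ge\sigma_0/2$ for $n\le m$. We abbreviate $\D_n=\D_{r_n,\sigma_n}$ and $\|\cdot\|_n=\|\cdot\|_{r_n,\sigma_n}$.

\begin{lemma}[Non-resonant normal form]\label{l:nf}
There is a real-analytic symplectic map $\Psi:\D_m\to\D_0$, preserving $\Ang$, such that
\[
H\circ\Psi=H_K+\eps g_m(\Lambda,z)+f_m,\qquad\|f_m\|_m\le M\eps2^{-m}.
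\]
The function $g_m$ is the last of a sequence $g_0,\dots,g_m$ of functions of $(\Lambda,z)$, which commute with $\Ang$ and satisfy
\begin{equation}\label{gn}
|g_n-g_{n-1}|\le C_12^{-n}\eps\rho^{-2}\quad\text{on }\D_n ,
\end{equation}
for a constant $C_1$. The restriction of $\Psi$ to real points extends to a diffeomorphism of $\R^2\times\T^2\times\R^4$ that moves $(\Lambda,z)$ by at most $\sqrt\eps$.
\end{lemma}

\begin{proof}
\emph{Divisors.} Let $0<|k|\le K_n$, and recall that $K_n\le Q/4$.

If $k_1q+k_2p\ne0$, then $|k_1+k_2\nu_*|\ge1/q-Qu/4\ge1/(2q)$. Moreover, $qu\le2/q$, $|k|u\le1/(2q)$ and $|k|\rho(n+1)^{-4}\le L/q$.

If $k_1q+k_2p=0$, then $q$ divides $k_2$, and $|k_1+k_2\nu_*|=|k_2|u\ge\max(qu,|k|u/3)$. Moreover, $q\le L(n+1)^2$, so that $\rho(n+1)^{-4}\le L^2u$.

In both cases $|k\cdot\omega|\ge c\max(qu,|k|r_n/c_0)$ on $S$, with $c$ independent of $c_0$. Passing from $S$ to $S_{r_n}$ changes $k\cdot\omega$ by at most $C|k|r_n$. We fix $c_0$ small enough and obtain
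\begin{equation}\label{div}
|k\cdot\omega(\Lambda)|\ge c\max(qu,\,|k|r_n)\qquad\text{for }\Lambda\in S_{r_n},\ 0<|k|\le K_n.
\end{equation}

\emph{Single iteration.} Suppose that after $n<m$ steps the hamiltonian on $\D_n$ is $H_K+\eps g_n+f_n$, with $\langle f_n\rangle=0$ and $\|f_n\|_n\le M\eps2^{-n}$, and that \eqref{gn} holds up to $n$. This is true for $n=0$. Split $f_n=f^{\le}+f^>$ according to whether $|k|\le K_n$, and set
\[
\chi=\sum_{0<|k|\le K_n}\frac{(f_n)_k}{ik\cdot\omega}\,e^{ik\cdot\lambda},\qquad\text{so that}\quad\{H_K,\chi\}=-f^\le .
\]
By \eqref{div},
\[
\|\chi\|_n+\|\partial_\lambda\chi\|_n\le C\|f_n\|_n/r_n,\qquad\|\chi\|_n\le C\|f_n\|_n/(qu).
\]
We apply \eqref{lie} with $r'=(r_n-r_{n+1})/2$ and $\sigma'=(\sigma_n-\sigma_{n+1})/2$. These satisfy $r'\ge c\rho(n+1)^{-5}$ and $\sigma'\ge c\max((n+1)^{-2},1/m)$, and $r'\le\sigma'$ for $c_0$ small. Therefore
\begin{equation}\label{theta}
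\theta\le C(n+1)^{11}2^{-n}\eps\rho^{-2}\le C/D^2 .
\end{equation}

Let $\D'=\D_{r_n-r',\sigma_n-\sigma'}$, with norm $\|\cdot\|'$. For $i\le n$, its distance to the boundary of $\D_i$ is at least $c\rho(i+1)^{-5}$ in $\Lambda$ and $c(i+1)^{-2}$ in $z$. Summing Cauchy's inequalities for \eqref{gn}, we get on $\D'$
\[
|\partial_\Lambda g_n|\le C(1+C_1\eps\rho^{-3}),\qquad|\partial_zg_n|\le C(1+C_1).
\]
Since $g_n$ does not depend on $\lambda$, and $r_n\ge c_0u$, it follows from \eqref{small} that
\begin{equation}\label{linear}
\|\{\eps g_n,\chi\}\|'\le C(1+C_1)\Big(\frac{\eps+\eps^2\rho^{-3}}u+\frac{\eps m}{qu}\Big)\|f_n\|_n\le\frac1{16}\|f_n\|_n ,
\end{equation}
provided that $D$ is large with respect to $C_1$. Also, $K_n(\sigma_n-\sigma_{n+1})\ge2$ gives $\|f^>\|_{n+1}\le\frac14\|f_n\|_n$.

After composition with $\Phi^1_\chi$, the hamiltonian is $H_K+\eps g_n+f^>+\{\eps g_n,\chi\}+F$, where
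\[
F=\int_0^1\Big(\{\eps g_n,\chi\}\circ\Phi_\chi^t-\{\eps g_n,\chi\}+\{f_n-(1-t)f^\le,\chi\}\circ\Phi_\chi^t\Big)dt .
\]
By \eqref{lie} and \eqref{linear}, $\|F\|_{n+1}\le3\theta\|f_n\|_n$. Both $f^>$ and $\{\eps g_n,\chi\}$ have zero average, so we put
\[
\eps g_{n+1}=\eps g_n+\langle F\rangle,\qquad f_{n+1}=f^>+\{\eps g_n,\chi\}+F-\langle F\rangle .
\]
Then $\|f_{n+1}\|_{n+1}\le\frac12\|f_n\|_n$, and $|g_{n+1}-g_n|\le C(n+1)^{11}4^{-n}\eps\rho^{-2}$ by \eqref{theta}. This last constant does not involve $C_1$. We can thus fix $C_1$ first and $D$ afterwards, and the induction closes. Commutation with $\Ang$ passes to Fourier components, hence to all the functions constructed.

\emph{The transformation.} The map $\Psi$ is the composition of the $m$ flows. On $\D'$, the $(\Lambda,z)$-components of the $n$-th vector field are bounded by $C(n+1)^62^{-n}\eps/\rho$. These bounds add up to at most $C\eps/\rho\le\sqrt\eps$. Multiply each real vector field by a smooth cut-off supported in $\D'$ and equal to $1$ along the trajectories issued from $\D_{n+1}$. The resulting flows give the extension.
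\end{proof}

We next integrate the averaged system. Let $\mu=2^{-m}$ and
\[
W=(S_{r_m/4}\cap\R^2)\times\T^2\times B(4\xi_0).
\]

\begin{lemma}[Integrable approximation]\label{l:int}
There is a real-analytic symplectic diffeomorphism $\Theta$ of $W$, preserving $\Lambda$ and $|z|$, such that
\[
H\circ\Psi\circ\Theta=h(J)+f,\qquad h=H_K+\eps\bar g_m .
\]
The function $f$ commutes with $\Ang$, is holomorphic on $W_{\eps^3}$, and satisfies $|f|\le\mu$ there. For $\Lambda\in S_{r_m/2}$, $|\Gamma_1|,|\Gamma_2|<R^2$ and $|i|+|j|\le5$,
\begin{equation}\label{whitney}
|\partial_\Lambda^i\partial_\Gamma^j(\bar g_m-\bar g_0)|\le C\eps\rho^{-2-|i|}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{gn} and \eqref{small}, $|g_n-g_0|\le C/D^2$. Hence, for $\Lambda\in S_{r_n}$, lemma \ref{l:sec} applies to $g_{n-1}+\tau(g_n-g_{n-1})$ for all complex $\tau$ with $|\tau|\le c2^n\rho^2/\eps$. This disc has radius larger than $2$. The normal forms are bounded and holomorphic in $\tau$, so Schwarz's lemma gives
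\[
|\bar g_n-\bar g_{n-1}|\le C2^{-n}\eps\rho^{-2}\qquad\text{for }\Lambda\in S_{r_n},\ |\Gamma_1|,|\Gamma_2|<4R^2.
\]
The distance from $S_{r_m/2}$ to the boundary of $S_{r_n}$ is at least $c\rho(n+1)^{-4}$. Summing Cauchy's inequalities over $n$ gives \eqref{whitney}.

Now regard the functions $\chi_j(\Lambda,z)$ associated with $g_m$ as hamiltonians on the whole phase space. Their flows fix $\Lambda$ and shift $\lambda$ by integrals of $\partial_\Lambda\chi_j$. The compositions converge to a symplectic map
\[
\Theta(\Lambda,\lambda,z)=\big(\Lambda,\ \lambda+\Xi(\Lambda,z),\ \varphi(\Lambda,z)\big),
\]
with $|\Xi|\le C/r_m\le C/\eps$ on $S_{r_m/2}\times\Delta_{2R}$. The function $\Xi$ is real on $W$, and its derivatives are $O(\eps^{-2})$ on $W_{\eps^3}$. So $|\im\Xi|\le C\eps$ there, and $\Theta(W_{\eps^3})\subset\D_m$. We take $f=f_m\circ\Theta$.
\end{proof}

In particular, the first and second derivatives of $h$ are bounded by $C$, and its fifth derivatives by $C\eps^{-2}$. The next lemma plays the role of steepness. Let
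\[
\mathcal L=\{v\in\R^4:v_1+v_2=v_3+v_4\}.
\]

\begin{lemma}[Variation of the energy along segments]\label{l:seg}
Let $J_0$ be the value of $J$ at a point of $W$ with $\Lambda\in\K$. For every unit vector $v\in\mathcal L$ and every $0<\ell\le\eps^4$,
\[
\max_{0\le\tau\le\ell}|h(J_0+\tau v)-h(J_0)|\ge c\,\eps\ell^4 .
\]
\end{lemma}

\begin{proof}
Write $v=(v',v'')\in\R^2\times\R^2$. By \eqref{whitney} and \eqref{small},
\[
|\partial_v^j(\bar g_m-\bar g_0)|\le CD^{-2}(1+|v'|/\sqrt\eps)^j\qquad(j\le4).
\]
The concavity of $H_K$ then gives $|\partial_v^2h(J_0)|\ge c|v'|^2-C\eps-CD^{-2}|v'|^2$. For $D$ large, this is at least $\eps$ as soon as $|v'|\ge C_2\sqrt\eps$, where $C_2$ does not depend on $D$.

If instead $|v'|<C_2\sqrt\eps$, then $v''=\pm(1,-1)/\sqrt2+O(\sqrt\eps)$ because $v\in\mathcal L$. For $j=3,4$ we get
\[
\eps^{-1}\partial_v^jh(J_0)=(\pm1/\sqrt2)^j\,\partial^j\bar g_0(J_0)+O(\sqrt\eps)+O(D^{-2}).
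\]
By \eqref{nd}, in both cases $\max_{2\le j\le4}|\partial_v^jh(J_0)|\ge c\eps$.

All norms on polynomials of degree at most $4$ are equivalent. So the Taylor polynomial of degree $4$ of $h(J_0+\tau v)-h(J_0)$ reaches $c\eps\ell^4$ in modulus on $[0,\ell]$. The remainder is at most $C\eps^{-2}\ell^5\le C\eps^2\ell^4$.
\end{proof}

We come to the second averaging. Define
\[
\hat\nu(J)=\frac{(\partial_{\Lambda_2}+\partial_{\Gamma_2})h}{(\partial_{\Lambda_1}+\partial_{\Gamma_2})h},\qquad N=\lfloor2^{m/300}\rfloor .
\]
Then $\mu\le N^{-300}$. Since $m\ge c\eps^{-1/4}$, the integer $N$ exceeds any fixed power of $1/\eps$.

\begin{lemma}[Trapping]\label{l:trap}
Let $\beta\in\R$ satisfy
\begin{equation}\label{dioph}
|k_1+k_2\beta|\ge c\eps|k|^{-2}\qquad\text{for all }k\in\mathbb Z^2\setminus\{0\}.
\end{equation}
Suppose that at time $t_0$ a solution of $h+f$ satisfies $\Lambda\in\K\cap S_{r_m/8}$, $|z|\le3\xi_0$ and $\hat\nu(J)=\beta$. Then
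\[
|J(t)-J(t_0)|<N^{-45}\qquad\text{for }|t-t_0|\le2^N .
\]
\end{lemma}

\begin{proof}
\emph{There is at most one resonance.} Let $J_0=J(t_0)$ and $\hat\omega=\nabla h(J_0)$. For $l\in\mathcal L$,
\[
l\cdot\hat\omega=(\hat\omega_1+\hat\omega_4)(l_1+l_2\beta)+l_3(\hat\omega_3-\hat\omega_4),\qquad\hat\omega_1+\hat\omega_4\ge c .
\]
Call $l\in\mathcal L\cap\mathbb Z^4$ resonant if $0<|l|\le N^3$ and $|l\cdot\hat\omega|<N^{-18}$. Two independent resonant vectors would have a non-zero integer combination $l$ with $l_3=0$, $|l|\le2N^6$ and $|l\cdot\hat\omega|\le2N^{-15}$. For this vector $(l_1,l_2)\ne0$, so \eqref{dioph} gives $|l\cdot\hat\omega|\ge c\eps N^{-12}$, a contradiction. Hence all resonant vectors lie on a line $\R l^0\subset\mathcal L$. If there are none, we choose $l^0\in\mathcal L\setminus\{0\}$ arbitrarily.

\emph{Domains.} We keep the cartesian variables, since $\Gamma_1$ or $\Gamma_2$ may vanish. For $\vartheta\in\mathbb C^4$, let $\mathcal T_\vartheta$ be the time-one flow of $\vartheta\cdot J$. It translates $\lambda$ and multiplies each $\zeta^\pm_j$ by an exponential. Let $T_0$ be the real, possibly degenerate, torus $\{J=J_0\}$, and put
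\[
U(r,\sigma)=\{\mathcal T_\vartheta Z:\ \dist(Z,T_0)<r,\ |\im\vartheta|<\sigma\},
\]
where $Z$ ranges over complex points. For small $r,\sigma$, this set is invariant under the real $\mathcal T_\vartheta$, and $|J-J_0|\le Cr$ on it. It also contains the ball of radius $d/2$ around each point of $U(r-d,\sigma)$.

A bounded holomorphic function $F$ on $U(r,\sigma)$ has a Fourier series $F=\sum_{l\in\mathbb Z^4}F_l$, where $F_l\circ\mathcal T_\vartheta=e^{il\cdot\vartheta}F_l$. Shifting the contour of integration in $\vartheta$ gives
\[
|F_l|\le e^{-d|l|}\sup|F|\quad\text{on }U(r,\sigma-d),\qquad 0\le d<\sigma .
\]
If $F$ commutes with $\Ang$, only vectors $l\in\mathcal L$ occur.

We take $r=N^{-22}$, $\sigma=N^{-1}$, and $U_j=U\big((1-\frac j{2N})r,(1-\frac j{2N})\sigma\big)$ for $0\le j\le N$. Then $U_0\subset W_{\eps^3}$. For $l\in\mathcal L\cap\mathbb Z^4$ with $l\notin\R l^0$ and $|l|\le N^3$, we have on $U_0$
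\[
|l\cdot\nabla h(J)|\ge N^{-18}-CN^3r\ge\tfrac12N^{-18}.
\]

\emph{Resonant normal form.} Suppose that on $U_j$ the hamiltonian is $h+G_j+F_j$, where $G_j$ has harmonics in $\R l^0$ only, $|G_j|\le CN^{12}\mu$ and $|F_j|\le2^{-j}\mu$. All these functions commute with $\Ang$. We start from $G_0=0$ and $F_0=f$.

Write $F_j=F^{\rm r}+F^{\rm n}+F^>$. The first two terms collect the harmonics $|l|\le N^3$ inside and outside $\R l^0$ respectively. Let $\chi$ be the sum of $(F_j)_l/(il\cdot\nabla h(J))$ over the harmonics of $F^{\rm n}$, so that $\{h,\chi\}=-F^{\rm n}$. There are $O(N^{12})$ such harmonics, hence on $U_j$
\[
|F^{\rm r}|+|F^{\rm n}|\le CN^{12}2^{-j}\mu,\qquad|\chi|\le CN^{30}2^{-j}\mu .
\]
On $U_{j+1}$ we have $|F^>|\le2^{-j}\mu\sum_{|l|>N^3}e^{-|l|/(2N^2)}\le2^{-j-2}\mu$.

Halfway between $U_j$ and $U_{j+1}$, a derivative costs a factor $CN^{23}$. So the vector field of $\chi$ is bounded there by $CN^{53}2^{-j}\mu$. This is much smaller than $N^{-23}$, and the flow from $U_{j+1}$ stays in the intermediate domain for unit time. Composition with $\Phi^1_\chi$ gives $G_{j+1}=G_j+F^{\rm r}$ and
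\[
F_{j+1}=F^>+\int_0^1\{G_j+F_j-(1-t)F^{\rm n},\chi\}\circ\Phi^t_\chi\,dt .
\]
The integral is at most $CN^{88}\mu\cdot2^{-j}\mu\le2^{-j-2}\mu$. The increments $F^{\rm r}$ have total size $CN^{12}\mu$. The induction therefore runs up to $j=N$.

The total transformation moves points by at most $CN^{53}\mu$. By running the flows backwards, we see that its inverse is defined on the real points within $r/8$ of $T_0$, and sends them within $r/4$ of $T_0$.

\emph{Confinement.} A real point with $|J-J_0|\le N^{-45}$ lies within $CN^{-45/2}\le r/8$ of $T_0$. As long as the solution satisfies this inequality, we may use the normalized actions $\tilde J$, which differ from $J$ by at most $CN^{53}\mu$. For a unit vector $v\perp l^0$, the function $v\cdot\tilde J$ commutes with $h+G_N$. Its time derivative is thus at most $CN^{22}2^{-N}\mu$. For $|t-t_0|\le2^N$, it follows that $J(t)$ stays within $CN^{53}\mu$ of the line $J_0+\R l^0$. The conservation of energy gives $|h(J(t))-h(J_0)|\le2\mu$.

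Suppose that $|J(t)-J_0|$ reaches $N^{-45}$ during this time. The projection of the path on the line then covers a segment of length $\frac12N^{-45}$ issued from $J_0$. On this segment
\[
|h-h(J_0)|\le CN^{53}\mu\le CN^{-247}.
\]
But by lemma \ref{l:seg} the left-hand side reaches $c\eps N^{-180}$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{barrier}]
Let $\delta=\min(c_1u,\sqrt\eps)$. Since $(H_K,\nu)$ are coordinates and $r_m\ge c_0u$, we can fix $c_1$ so that the conditions $\dist(\Lambda,\K_0)\le2\eps^{1/4}$ and $|\nu(\Lambda)-\nu_*|\le3\delta$ imply $\Lambda\in\K\cap S_{r_m/8}$. For $D$ large, \eqref{small} and \eqref{whitney} give $\delta\ge\eps$ and
\[
|\hat\nu(J)-\nu(\Lambda)|\le C(\eps+\eps^2\rho^{-3})\le\delta\qquad\text{on }W.
\]

There is a number $\beta$ satisfying \eqref{dioph} with $|\beta-\nu_*|\le\eps$. Indeed, for each $k_2\ge1$ only $O(k_2)$ integers $k_1$ matter, and each excludes an interval of length at most $2c\eps k_2^{-3}$. The total length is less than $2\eps$ if the absolute constant $c$ is small.

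Let $(\tilde\Lambda,\tilde\lambda,\tilde z)(t)$ be the preimage of the solution under the extension of $\Psi$. It is a continuous curve with $|\tilde z|\le3\xi_0$ and $|\nu(\tilde\Lambda)-\nu(\Lambda)|\le C\sqrt\eps$. Take $C_0=C+3$. There is then an interval $[t_1,t_2]$ on which $\nu(\tilde\Lambda)$ goes from one of the values $\nu_*\pm3\delta$ to the other, while staying between them. In particular,
\begin{equation}\label{cross}
|\tilde\Lambda(t_2)-\tilde\Lambda(t_1)|\ge c\eps .
\end{equation}
On $[t_1,t_2]$ the curve lies in $W$, and its preimage under $\Theta$ is a solution of $h+f$. Along this solution $\hat\nu$ takes all values in $[\nu_*-2\delta,\nu_*+2\delta]$, so it equals $\beta$ at some time $t_0$. Since $c\eps>2N^{-45}$, lemma \ref{l:trap} and \eqref{cross} imply $t_2-t_1>2^N\ge\exp\exp(cQ)$.
\end{proof}

\subsubsection{Location of the barriers}
From now on $D$ is fixed, and constants may depend on it.

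\begin{lemma}[Admissible ratios]\label{l:arith}
Let $\nu'$ belong to a fixed compact subset of $]0,1[$, and let $\eps$ be small.
\begin{enumerate}
\item[(a)] For $Q=(D\eps^2)^{-1/5}$, there is a $Q$-admissible number within $D\sqrt\eps$ of $\nu'$.
\item[(b)] For $Q=2/(D\sqrt\eps)$, there is one within $2\eps^{3/8}$ of $\nu'$. There is one within $2D\sqrt\eps$, unless $\nu'$ belongs to a set of measure at most $C\eps^{1/4}$.
\item[(c)] For a fixed irreducible $p/q\in\,]0,1[$ and a fixed $D'\ge D$, the numbers $p/q\pm D'\sqrt\eps$ are $Q$-admissible with $Q=2/(qD'\sqrt\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Dirichlet's theorem gives an irreducible $p/q$ with $q\le Q$ and $|q\nu'-p|\le1/Q$. Let $u_1=\max(D\sqrt\eps/q,\,D\eps^2q^3)$. As $D\eps^2Q^5=1$, we have $qu_1\le1/Q$ and $u_1\le\max(D\sqrt\eps,Q^{-2})=D\sqrt\eps$. Moving $\nu'$ away from $p/q$ by $u_1$ gives a number satisfying \eqref{adm}.

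(b) Take an irreducible $p/q$ with $q\le\eps^{-3/8}$ and $|\nu'-p/q|\le\eps^{3/8}/q$. Then $\nu_*=p/q+D\sqrt\eps/q$ satisfies \eqref{adm}, the last condition being $q^4\le\eps^{-3/2}$. Its distance to $\nu'$ is at most $\eps^{3/8}/q+D\sqrt\eps$. This is at most $2D\sqrt\eps$ if $q\ge\eps^{-1/8}$. The numbers within $\eps^{3/8}/q$ of a fraction with $q<\eps^{-1/8}$ form a set of measure at most $C\eps^{3/8}\eps^{-1/8}$.

(c) This is immediate from \eqref{adm}.
\end{proof}

\subsubsection{Confinement of the eccentricities and proof of the main theorem}
In each case of theorem \ref{main} there are $Q\ge c\eps^{-\ea}$ and $Q$-admissible numbers $\nu_\pm$ with
\[
\nu_-+C_0\sqrt\eps\le\nu(0)\le\nu_+-C_0\sqrt\eps,\qquad\nu_+-\nu_-\le C\eps^{\eb}.
\]
In cases (i)--(iii), apply part (a) or (b) of lemma \ref{l:arith} to $\nu'=\nu(0)\pm(C_0\sqrt\eps+d)$, where $d$ is the distance given there. In case (iv), apply part (c) with $D'=R_0+C_0+D$.

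Follow the solution, in either direction of time, as long as
\[
\Lambda\in\K,\qquad|z|\le2\xi_0,\qquad\nu_--C_0\sqrt\eps\le\nu\le\nu_++C_0\sqrt\eps .
\]
The conservation of energy gives $|H_K(\Lambda(t))-H_K(\Lambda(0))|\le C\eps$. Since $\nu$ varies by at most $C\eps^\eb$, we get $|\Lambda(t)-\Lambda(0)|\le C\eps^\eb\le\eps^{1/4}$. As in \cite{Nek,BN}, the eccentricities are then controlled by the angular momentum: the identity $|z|^2=2(\Lambda_1+\Lambda_2-\Ang)$ yields \eqref{conf}.

The solution can therefore leave this region only through one of the two bounds on $\nu$. To do so it must take both values $\nu_+\pm C_0\sqrt\eps$, or both values $\nu_-\pm C_0\sqrt\eps$. By theorem \ref{barrier} this requires a time longer than $\exp\exp(cQ)$.

The last assertion of theorem \ref{main} follows from lemma \ref{l:nd} and $m_1/m_2=\kappa/\sqrt\alpha$. \qed

\section{The spatial problem and larger eccentricities}\label{s:space}
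In space, Poincar\'e's variables include $z\in\R^8$, with
\[
\tfrac12|z|^2=\sum_j\Lambda_j\Big(1-\sqrt{1-e_j^2}\,\cos\iota_j\Big),
\]
where the $\iota_j$ are the inclinations. The vertical angular momentum is $\Ang=\Lambda_1+\Lambda_2-|z|^2/2$. The secular system is no longer known to be integrable, but the first averaging still applies.

\begin{theorem}[Stability in the plane or in space]\label{space}
Let $m_1,m_2>0$ be arbitrary and let $\K_0$ be compact. Suppose that $\xi^2<2\min_j\Lambda_j$ and $a_1(1+e_1)<a_2(1-e_2)$ whenever $\Lambda\in\K_0$ and $|z|\le\xi$. Fix $\xi_0<\xi$. For $\eps$ small, every solution with $\Lambda(0)\in\K_0$ and $|z(0)|\le\xi_0$ satisfies \eqref{conf} for $|t|\le\exp(c\eps^{-\ea})$, in each of the cases (i)--(iv) of theorem \ref{main}.
\end{theorem}

\begin{proof}
The hypotheses make $P$ analytic near $\K\times\T^2\times B(\xi)$ for some compact neighbourhood $\K$ of $\K_0$. Lemma \ref{l:nf} uses neither the dimension of $z$, nor the smallness of $\xi$, nor the form of $g_0$. We repeat the proof of theorem \ref{barrier} up to \eqref{cross}, omitting $\hat\nu$ and $\beta$, for solutions with $|z|\le(\xi_0+\xi)/2$. On $[t_1,t_2]$ we have $|\dot{\tilde\Lambda}|=|\partial_\lambda f_m|\le C\eps2^{-m}$. Hence $t_2-t_1\ge c2^m\ge e^{cQ}$. The rest of the proof of theorem \ref{main} is unchanged.
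\end{proof}

\section{The 5:2 resonance and the limits of the result}\label{s:ex}
The planetary example of \cite{BN} has $\nu=2/5$. Only finitely many points of $\mathcal E$ have $\alpha=(2/5)^{2/3}$. So, for all but finitely many ratios $m_1/m_2$, case (iv) of theorem \ref{main} applies at this resonance. Solutions with small eccentricities starting within $O(\sqrt\eps)$ of the resonant torus remain within $O(\sqrt\eps)$ of the resonant actions up to time $\exp\exp(c/\sqrt\eps)$. Theorem \ref{space} covers the remaining mass ratios with the time $\exp(c/\sqrt\eps)$.

We have not computed $\eps_0$, $\xi_0$ or the points of $\mathcal E$. We therefore claim no improvement of the numerical thresholds of \cite{BN}, and nothing about the actual masses of Jupiter and Saturn.

Three questions remain open, and the comments on them are only heuristic.
\begin{enumerate}
\item Does $\ea=\eb=1/2$ hold for every initial condition? We suspect not. At distance $u$ from a resonance of low order, the secular motion makes the frequency ratio oscillate by about $\eps^2/u^3$. For $u<\eps^{2/5}$ this exceeds the spacing $u^2$ of the neighbouring resonances, which have order $1/u$.
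\item Is the double exponential optimal? It is the time one expects for Arnold diffusion along resonances of exponentially small width, but we construct no drifting orbit.
\item Can the assumptions on $\mathcal E$ and $\xi_0$ be removed? We expect the first to be unnecessary. The second excludes separatrices of the secular system, along which a faster drift seems possible.
\end{enumerate}

\appendix
\section{Proof of lemma \ref{l:sec}}\label{a:sec}
By scaling we may take $R=1$ and $\Omega_1-\Omega_2=1$. Let $R_j=2+2^{1-j}$. Suppose that on $\Delta_{R_j}$ the hamiltonian is $b_j(\Gamma)+f_j$, where $f_j$ commutes with $\Gamma_1+\Gamma_2$ and $|f_j|\le\eta_j$. We start from $f_0=f$ and $\eta_0=\eta$.

The average $[f_j]$ of $f_j$ along the $2\pi$-periodic flow of $\Gamma_1$ commutes with $\Gamma_1$ and $\Gamma_2$. It is therefore a holomorphic function of $\Gamma$. Put $b_{j+1}=b_j+[f_j]$. On the polydisc of radius $R_j-2^{-j}/3$, Cauchy's inequalities give
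\[
|\partial b_{j+1}-1|\le C\sum_{i\le j}2^i\eta_i\le\tfrac12 ,
\]
as long as the sum is small. On this polydisc define
\[
\chi_j=\frac1{2\pi\,\partial b_{j+1}}\int_0^{2\pi}t\,(f_j-[f_j])\circ\Phi_{\Gamma_1}^t\,dt .
\]
Then $|\chi_j|\le C\eta_j$, and $\chi_j$ commutes with $\Gamma_1+\Gamma_2$. Consequently
\[
\{b_{j+1},\chi_j\}=-\partial b_{j+1}\,\{\chi_j,\Gamma_1\}=-(f_j-[f_j]).
\]
The time-one flow of $\chi_j$ moves the points of $\Delta_{R_{j+1}}$ by at most $C2^j\eta_j$. It turns the hamiltonian into $b_{j+1}+f_{j+1}$, with
\[
f_{j+1}=\int_0^1t\,\{f_j-[f_j],\chi_j\}\circ\Phi^t_{\chi_j}\,dt,\qquad|f_{j+1}|\le C4^j\eta_j^2 .
\]
For $\eta$ small, induction gives $\eta_j\le8^{-j}\eta$, which justifies the smallness assumptions made above. The compositions converge uniformly on $\Delta_2$, holomorphically in the parameters, to a map $\varphi$ with $|\varphi-\mathrm{id}|\le C\eta$.

Each $\chi_j$ commutes with $\Gamma_1+\Gamma_2$ and is therefore even, so $\varphi(0)=0$. For real data, $\varphi$ preserves the real spheres of radius at most $1$ and is $C^1$-close to the identity. Hence it is a diffeomorphism of the corresponding balls. \qed

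\section{Proof of lemma \ref{l:nd}}\label{a:nd}
\subsection{A formula for the Birkhoff coefficients}
Here we use Poincar\'e's variables before the rotation by $\vartheta(\Lambda)$. Write
\[
a_2\langle|\mathbf r_1-\mathbf r_2|^{-1}\rangle=1+\alpha^2V/8 .
\]
We use the following classical consequences of the expansion in Legendre polynomials $\Leg_n$ (see \cite{LB}). The function $V$ is a power series in $e_1^2$, $e_2^2$ and $\alpha e_1e_2\cos\psi$, whose coefficients are even holomorphic functions of $\alpha$ in the unit disc. Moreover, with $G=\sqrt{1-e_2^2}$,
\begin{align}
V|_{\alpha=0}&=(2+3e_1^2)\,G^{-3},\label{V1}\\
V|_{e_2=0}&=2+3e_1^2+\tfrac98\alpha^2\big(1+5e_1^2+\tfrac{15}8e_1^4\big)+O(\alpha^4),\label{V2}\\
V|_{e_1=0}&=8\sum_{n\ge2}\alpha^{n-2}\Leg_n(0)^2\,G^{-n}\Leg_{n-1}(1/G).\label{V3}
\end{align}

On the complex cone $\Gamma_1=-\Gamma_2=\Lambda_1s$, we have $e_1^2=2s-s^2$, $G=1+\kappa s$ and
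\[
\alpha e_1e_2\cos\psi=2Y\sqrt{(1-s/2)(1+\kappa s/2)},\qquad Y=i\alpha\sqrt\kappa\,s\cos\psi .
\]
Thus $E=V-V|_{s=0}$ is a power series in $s$, $\kappa s$ and $Y$. By \eqref{LL}, its linear part is $A(1-\kappa)s-BY$, where
\[
A=2b^{(1)}_{3/2}/\alpha=6+O(\alpha^2),\qquad B=4b^{(2)}_{3/2}/\alpha^2=15+O(\alpha^2).
\]
Write this linear part as $sw$, with $w=w_0+w_1\cos\psi$, and put
\[
\Omega^2=w_0^2-w_1^2=A^2(1-\kappa)^2+B^2\alpha^2\kappa,\qquad t=w_0/\Omega .
\]
Eliminating $Y=(w_0s-sw)/B$ gives
\begin{equation}\label{Eser}
E=sw+\sum_{i+j\ge2}c_{ij}\,s^i(sw)^j .
\end{equation}
The $c_{ij}$ belong to $\mathcal M[\kappa]$, where $\mathcal M$ is the field of meromorphic functions of $\alpha$ in the unit disc. They are even in $\alpha$ and regular for $0\le\alpha<1$. Inverting \eqref{Eser}, we find
\[
s=\sum_{n\ge1}E^n\sum_{j=1}^{2n-1}d_{nj}w^{-j},
\]
where the $d_{nj}$ are polynomials in the $c_{ij}$. For $n=1,2,3,4$, the top coefficient $d_{n,2n-1}$ equals $1,\ -c_{20},\ 2c_{20}^2,\ -5c_{20}^3$ respectively. Define
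\[
I(E)=\sum_{n\ge1}I_nE^n,\qquad I_n=\sum_{j=1}^{2n-1}d_{nj}\,\Omega^{-j}\,\Leg_{j-1}(t),
\]
and let $E=\sum_n\phi_nI^n$ be the inverse series. Changing the sign of $\Omega$ only changes $I$ into $-I$. When $\operatorname{Re}t>0$, Laplace's integral for the Legendre polynomials says that the mean of $w^{-j}$ over $\psi$ is $\Omega^{-j}\Leg_{j-1}(t)$. In that case
\begin{equation}\label{mean}
I(E)=\frac1{2\pi}\int_0^{2\pi}s(E,\psi)\,d\psi .
\end{equation}

We claim that \emph{$\partial^j\bar g_0(\Lambda,0)$ is a non-vanishing multiple of $\phi_j$.} Suppose first that $0<\kappa<1$ and $\Omega>0$, and let $E\neq0$ be small. Since $\operatorname{Re}w>0$, the function $s(E,\psi)$ has a periodic square root. So
\[
\zeta_1^\pm=\sqrt{\Lambda_1s}\;e^{\mp i\psi},\qquad\zeta_2^\pm=i\sqrt{\Lambda_1s}
\]
defines a small closed loop on which $\Gamma_1+\Gamma_2=0$ and $g_0$ is constant. By \eqref{mean}, the form $\frac1{2i}\sum_j(\zeta_j^+d\zeta_j^--\zeta_j^-d\zeta_j^+)$ has integral $2\pi\Lambda_1I(E)$ on this loop.

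This integral is a symplectic invariant. In the coordinates of lemma \ref{l:sec}, $\Gamma_1=-\Gamma_2$ is a non-zero constant $\Gamma$ on the loop, determined by
\[
\bar g_0(\Lambda,\Gamma,-\Gamma)-\bar g_0(\Lambda,0)=-\frac{m_1m_2\alpha^2}{8a_2}E .
\]
The integral then equals $2\pi n\Gamma$, where $n$ is the difference of the winding numbers of $\zeta_1^-$ and $\zeta_2^-$. This integer is non-zero because $I\not\equiv0$, and it is constant by continuity. Hence
\[
\partial^j\bar g_0(\Lambda,0)=-\frac{m_1m_2\alpha^2}{8a_2}\,j!\,\Big(\frac n{\Lambda_1}\Big)^j\phi_j\qquad(j\ge1).
\]
Both sides are analytic in $\Lambda$ on the connected set $\{\alpha<1\}$. The identity therefore holds everywhere, and the claim follows.

\subsection{The exceptional set}
Since $\Omega^{j-1}\Leg_{j-1}(w_0/\Omega)$ is a polynomial in $w_0$ and $\Omega^2$, the expressions
\[
F_3=\Omega^{10}(I_1I_3-2I_2^2),\qquad F_4=\Omega^{15}(I_1^2I_4-5I_2^3)
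\]
belong to $\mathcal M[\kappa]$. Suppose that $\Omega\ne0$. By reversion of series, $\phi_3=0$ is equivalent to $F_3=0$, and $\phi_3=\phi_4=0$ is equivalent to $F_3=F_4=0$. Let $\mathcal E$ be the set of common zeros of $F_3$ and $F_4$ in $]0,1[\,\times\,]0,\infty[$. We prove two facts.

\medskip\noindent\emph{(A) For each $\alpha\in\,]0,1[$, the polynomial $F_3(\alpha,\cdot)$ is not zero.}

Let $\kappa\to+\infty$ and use the variable $s'=\kappa s$. Then $E$ converges coefficientwise, uniformly in $\psi$, to \eqref{V3} with $G=1+s'$, minus its constant term. Taking $t>0$, we see from \eqref{mean} that $\kappa^{-3}\phi_3$ tends to the coefficient of $s'^3$ in \eqref{V3}. All derivatives of $\Leg_{n-1}$ at $1$ are non-negative, so \eqref{V3} has positive coefficients as a series in $-s'$. The limit is therefore not zero.

\medskip\noindent\emph{(B) Every common root of $F_3$ and $F_4$ in the algebraic closure of $\mathcal M$ is a root of $\Omega^2$.}

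Such a root is a convergent Puiseux series $\kappa(\alpha)$. It has a limit $\kappa_0\in\mathbb C\cup\{\infty\}$ as $\alpha\to0^+$. Suppose that $\Omega\neq0$ along it, so that $\phi_3=\phi_4=0$ for small $\alpha>0$. Choose the sign of $\Omega$ so that $\operatorname{Re}t\ge0$. If $\kappa_0\neq1$, then $t\to1$ and \eqref{mean} applies. By \eqref{V1}, at $\alpha=0$ we have
\[
E=(2+6s-3s^2)(1+\kappa s)^{-3}-2=\sum_jE_js^j,
\]
with
\[
E_2=12\kappa^2-18\kappa-3,\quad E_3=-\kappa(20\kappa^2-36\kappa-9),\quad E_4=6\kappa^2(5\kappa^2-10\kappa-3).
\]

\emph{Case $\kappa_0\notin\{0,1\}$.} If $\kappa_0$ is finite, then $\phi_j\to E_j(\kappa_0)$. A common root of the two quadratic factors in $E_3$ and $E_4$ would satisfy $4\kappa_0+3=0$, and $-3/4$ is not a root. If $\kappa_0=\infty$, the variable $s'$ gives $\kappa^{-3}\phi_3\to-20$. Both alternatives contradict $\phi_3=\phi_4=0$.

\emph{Case $\kappa_0=0$.} The $\phi_j$ are holomorphic in $(\kappa,\alpha^2)$ near the origin. When $\alpha=0$ or $\kappa=0$, the function $E$ does not depend on $\psi$, and the $\phi_j$ are its Taylor coefficients. So \eqref{V1} and \eqref{V2} give
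\[
\phi_3=9\kappa-\tfrac{135}{16}\alpha^2+O(|\kappa|^2+|\alpha|^4),\qquad\phi_4=\tfrac{135}{64}\alpha^2+O(|\kappa|^2+|\alpha|^4).
\]
The origin is an isolated common zero, again a contradiction.

\emph{Case $\kappa_0=1$.} Here $\Omega\to0$ and the $c_{ij}$ converge, with $c_{20}\to E_2(1)=-9$ and $c_{30}\to E_3(1)=25$. Regard $\Omega^{-4}F_3$ and $\Omega^{-6}F_4$ as polynomials $G_3,G_4$ in two independent variables $(t,\Omega)$, with coefficients that are polynomials in the $c_{ij}$. The values of $d_{n,2n-1}$ give
\begin{align*}
G_3&=2c_{20}^2\,(\Leg_4-\Leg_2^2)(t)+O\big(|\Omega|(1+|t|)^3\big),\\
G_4&=-5c_{20}^3\,(\Leg_6-\Leg_2^3)(t)+O\big(|\Omega|(1+|t|)^5\big).
\end{align*}
Now $\Leg_4-\Leg_2^2=(17t^2-1)(t^2-1)/8$, while $\Leg_6-\Leg_2^3$ equals $384/4913$ at $t^2=1/17$. Hence $G_3=G_4=0$ forces $t\to1$.

At $t=1$ all the $\Leg_j$ equal $1$, so $I(E)$ is the inverse of the series \eqref{Eser} with $w=\Omega$. Reversion then gives
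\[
G_3(1,\Omega)=-c_{30}\Omega+O(\Omega^2),\qquad G_4(1,\Omega)=5c_{20}c_{30}\Omega+O(\Omega^2).
\]
Using $\Leg_n'(1)=n(n+1)/2$, we find at $(t,\Omega)=(1,0)$
\[
\det\frac{\partial(G_3,G_4)}{\partial(t,\Omega)}=\det\begin{pmatrix}8c_{20}^2&-c_{30}\\-60c_{20}^3&5c_{20}c_{30}\end{pmatrix}=-20\,c_{20}^3c_{30},
\]
which stays away from $0$. So $(1,0)$ is the only common zero of $G_3$ and $G_4$ in a neighbourhood that does not depend on $\alpha$. This contradicts $\Omega\ne0$ and proves (B).

\medskip
By (B), the greatest common divisor of $F_3$ and $F_4$ in $\mathcal M[\kappa]$ divides a power of $\Omega^2$. Hence $\Omega^{2j}=U_3F_3+U_4F_4$ for some $j$ and some $U_3,U_4\in\mathcal M[\kappa]$. Since $\Omega^2>0$ on $]0,1[\,\times\,]0,\infty[$, a point of $\mathcal E$ can only lie over a pole of a coefficient of $U_3$ or $U_4$. There are finitely many such poles with $\alpha\le\alpha_+$. By (A), each of them carries finitely many values of $\kappa$. \qed

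\end{document}
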